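\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\thesection}{\Roman{section}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\separation}{\begin{center}\rule{3cm}{1pt}\end{center}}
\newcommand{\rem}{\smallskip\noindent\textit{Remark: }}
\newcommand{\R}{\mathcal R}
\newcommand{\Ss}{\mathcal S}
\newcommand{\T}{\mathcal T}
\newcommand{\N}{\mathbb N}

\begin{document}

\begin{center}
{\bfseries\Large Strongly treeable groups\\[2pt] are measure strongly treeable}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

By a theorem of Ab\'ert and Weiss (\cite{AW}), no free probability measure
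preserving (pmp) action of a finitely generated group has larger cost than the
Bernoulli shift. We prove that the Bernoulli shift is also the hardest free action
to equip with a treeing, even when it is compared with actions that preserve no
measure. For a locally compact second countable (lcsc) group, the Poisson point
process plays the same role. It follows that every strongly treeable group is
measure strongly treeable (th.~\ref{main}).

\separation

A \emph{treeing} of an action puts a tree on each orbit in a Borel way, after
passing to a cross section if the group is not discrete. Conley, Gaboriau, Marks
and Tucker-Drob (\cite{CGMT}) distinguish four classes of lcsc groups:
\[
\mathbf{BST}\subset\mathbf{MST}\subset\mathbf{ST}\subset\mathbf{T}.
\]
A group is \emph{treeable} if one of its free pmp actions is treeable almost
everywhere, and \emph{strongly treeable} if all of them are. It is \emph{measure
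strongly treeable} if every free Borel action is treeable almost everywhere for
every Borel probability measure, and \emph{Borel strongly treeable} if no null set
has to be discarded. Equality on the right is Question~VI.2 of Gaboriau
(\cite{Gab00}). To our knowledge, none of the three inclusions was known to be an
equality.

The middle inclusion matters in practice. To place the finitely generated planar
and elementarily free groups and $\mathrm{Isom}(\mathbb H^2)$ in $\mathbf{MST}$,
the authors of \cite{CGMT} need constructions that work without an invariant
measure. It is also the stronger property that passes to subgroups by induction of
actions, since an induced action need not preserve a probability measure. Chen,
Tserunyan and Tucker-Drob (\cite{CTT}) recently showed that each of the first three
classes is closed under finite index extensions. We show that two of these classes
coincide.

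\begin{theorem}[th.~\ref{main}]
For a noncompact lcsc group $G$, the following are equivalent:
\begin{enumerate}
\item the Poisson action of $G$ is treeable almost everywhere;
\item $G$ is strongly treeable;
\item $G$ is measure strongly treeable.
\end{enumerate}
\end{theorem}

Compact groups belong to all four classes, so $\mathbf{MST}=\mathbf{ST}$. In
particular, strong treeability passes to all closed subgroups
(cor.~\ref{subgroups}).

\medskip

The theorem rests on a descent result: a countable equivalence relation, with an
arbitrary measure, is treeable as soon as its Bernoulli extension is
(th.~\ref{descent}). The same holds for free factors with treeable complement, and
for geometric dimension at most $d$ when $d\geq3$. For countable groups, we obtain
one random graph that serves for all measures at once (th.~\ref{countable}).

Independent labels can be imitated locally by labelling the pieces of a fine
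partition at random. This is the device of Ab\'ert and Weiss (see also \cite{TD}).
It only gives approximations, and approximate treeability (see \cite{GST}) is
strictly weaker than treeability. We therefore replace treeings by
\emph{rewritings} (def.~\ref{rewriting}), which can be composed, and show that an
infinite composition of approximate solutions is an exact one
(lem.~\ref{composition}). This step is akin to the Mittag-Leffler criterion for
projectivity of Raynaud and Gruson (\cite{RG}). We then return to treeings through
an action on a field of trees, in the sense of Alvarez (\cite{Alv}).

\separation

Throughout, $\R$ is a countable Borel equivalence relation on a standard Borel
space $X$, and $\Ss$ is a Borel subrelation of $\R$. A \emph{class} means an
$\R$-class. We assume neither invariance nor quasi-invariance of a Borel
probability measure $\mu$ on $X$. A property holds \emph{$\mu$-almost everywhere}
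if it holds after restriction to an $\R$-invariant Borel set of full measure. All
choices among countably many objects are made in a Borel way, by the
Lusin--Novikov theorem (\cite[18.10]{Kec95}).

\section{Rewritings and treeability}

We first define rewritings, for paths and for chains. We then show that flat
rewritings of paths detect treeings (prop.~\ref{paths}), and that flat rewritings
of chains detect geometric dimension (prop.~\ref{chains}). The main theorem only
uses paths, with $\Ss$ the equality relation.

\subsection{Paths, chains and rewritings}

\noindent\textit{First fundamental example: }
A \emph{path} is a sequence $(x_0,\dots,x_n)$, with $n\geq0$, of points of one
class. Its \emph{steps} are the pairs $(x_i,x_{i+1})$. It is \emph{reduced} if
$x_i\neq x_{i+1}$ and $x_i\neq x_{i+2}$ for all $i$, and no two consecutive steps
lie in $\Ss$. Reduced paths are the normal forms in the free product of the
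groupoid $\Ss$ with the free groupoid on the graph $\R\smallsetminus\Ss$. They are
multiplied by concatenating from left to right and applying the moves
\[
(x,x)\to(x),\qquad (x,y,x)\to(x),\qquad
(x,y,z)\to(x,z)\ \text{ if both steps are in }\Ss .
\]
For a subset $B$ of a class, let $P(B)$ be the groupoid of reduced paths with all
their vertices in $B$. Two paths are \emph{parallel} if they have the same origin
and the same endpoint. Fix a Borel linear order on $X$, and let $E(B)$ be the set
of one-step paths $(x,y)\notin\Ss$ in $B$ with $x<y$.

\medskip

\noindent\textit{Second fundamental example: }
Fix $d\geq2$. For a subset $B$ of a class, let $P(B)$ be the group of finitely
supported integral $d$-chains of the full simplex on $B$. Two chains are
\emph{parallel} if they have the same boundary. Let $E(B)$ be the basis formed by
the simplices $x_0<\dots<x_d$.

\medskip

The following definition applies to both examples.

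\begin{definition}[Rewriting]\label{rewriting}
A rewriting of a class $C$ is an endomorphism $q$ of $P(C)$ such that $q(p)$ is
parallel to $p$ for every $p$. In the case of paths, $q$ must also fix the steps in
$\Ss$. It is flat on $B\subset C$ if parallel elements of $P(B)$ have the same
image, and flat if it is flat on $C$. A (flat) rewriting of $\R$ is a choice of a
(flat) rewriting of each class such that $p\mapsto q(p)$ is Borel.
\end{definition}

Three facts follow directly from the definition.
\begin{itemize}
\item A map that sends each $e\in E(C)$ to a parallel element extends to a unique
rewriting of $C$. The extension is Borel if the data are.
\item The restriction of $q$ to $P(B)$ is determined by its restriction to $E(B)$.
If $B\subset B'$ and $q(E(B))\subset P(B')$, then $q(P(B))\subset P(B')$.
\item A composition of rewritings is a rewriting. So is the limit of a sequence of
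rewritings that is eventually constant at each $p$.
\end{itemize}

\subsection{Flat rewritings and free products}

Let $\T\subset\R\smallsetminus\Ss$ be a graph. We say that $\T$ \emph{collapses to
a tree} on a class $C$ if identifying each $\Ss$-class in $C$ to a point, and
keeping all edges, gives a tree. Equivalently, any two points of $C$ are joined by
exactly one reduced path with steps in $\Ss\cup\T$.

\begin{definition}
The relation $\R$ is treeable over $\Ss$ if some Borel graph
$\T\subset\R\smallsetminus\Ss$ collapses to a tree on every class.
\end{definition}

This says that $\R$ is the free product of $\Ss$ and a treeable subrelation, in the
sense of \cite{Gab00}. When $\Ss$ is equality, it says that $\R$ is treeable. For
that case we will also use the following characterization.

\begin{theorem}[Alvarez, {\cite[\S I.2]{Alv}}]\label{alvarez}
The relation $\R$ is treeable if and only if it acts on a Borel field of countable
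trees over $X$ so that the action on the space of vertices has a Borel fundamental
domain.
\end{theorem}

The next proposition is a relative form of the fact that treeable relations behave
like free groupoids (compare \cite{Alv}, \cite{Kid}). The contraction at the end of
its proof is the one used in \cite{Alv}, and earlier in \cite{Gab00} and
\cite[prop.~3.3]{JKL}.

\begin{proposition}\label{paths}
The relation $\R$ is treeable over $\Ss$ if and only if it has a flat rewriting of
paths.
\end{proposition}

\begin{proof}
Suppose that $\T$ collapses to a tree on every class. Send $p$ to the unique
parallel reduced path with steps in $\Ss\cup\T$. Such paths form a subgroupoid, so
this is a flat rewriting.

Conversely, let $q$ be flat. Let $s(x,y)$ be the common image under $q$ of the
paths from $x$ to $y$. Then $s(x,y)s(y,z)=s(x,z)$, and $s(x,y)=(x,y)$ for every
step in $\Ss$.

Let $\mathcal A_x$ be the set of reduced paths with origin $x$. If $p\in\mathcal
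A_x$ ends at $y$ and $z\neq y$, declare $p$ and $p\cdot(y,z)$ \emph{equivalent}
when $(y,z)\in\Ss$, and \emph{adjacent} when $(y,z)\in\R\smallsetminus\Ss$. Two
elements $p,p'$ of $\mathcal A_x$ are joined by exactly one reduced path made of
such moves, namely the lift of $p^{-1}p'$. So the adjacency graph becomes a tree
when the equivalence classes are collapsed.

The relation $\R$ acts on this field by $(x',x)\cdot p=s(x',x)p$, and the set $L$
of closed reduced paths is a fundamental domain. Explicitly, let $L_C$ be the set
of loops based in the class $C$ of $x$. The map $p\mapsto s(y,x)p$, where $y$ is
the endpoint of $p$, is a bijection from $\mathcal A_x$ to $L_C$. It turns the move
$p\mapsto p\cdot(y,z)$ into
\[
c\longmapsto s(z,y)\cdot c\cdot(y,z),
\]
which does not involve $x$. We thus get a Borel equivalence relation $\Ss'$ and a
Borel graph $\T'$ on $L$, such that collapsing $\Ss'$ turns $\T'$ into a tree on
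each $L_C$.

The $\Ss'$-class of a loop consists of its conjugates by steps in $\Ss$. Identify
$X$ with the set of trivial loops. Then $X$ is $\Ss'$-invariant and
$\Ss'|_X=\Ss$. A nontrivial loop has at least one step outside $\Ss$, and
conjugation by $\Ss$ does not change the list of these steps. Hence its
$\Ss'$-class contains exactly one loop whose first step is outside $\Ss$. Join this
loop to all the other members of its $\Ss'$-class, and add the new edges to $\T'$.
Call the result $\T''$. We have replaced some vertices of a tree by stars. So
$\T''$ becomes a tree on each $L_C$ when only the $\Ss$-classes in $X$ are
collapsed.

For each $c\in L\smallsetminus X$, choose an edge of $\T''$ from $c$ to a vertex
strictly closer to $X$. The chosen edges form a forest with exactly one point of
$X$ in each component. This defines a Borel retraction $r:L\to X$. Contracting the
chosen edges in the collapsed tree gives a tree whose vertices are the
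$\Ss$-classes in $C$. Therefore the pairs $\{r(c),r(c')\}$, where $\{c,c'\}$ runs
over the edges of $\T''$ that were not chosen, form a Borel graph that collapses to
a tree on every class.
\end{proof}

\subsection{Flat rewritings and geometric dimension}

We say that $\R$ has \emph{geometric dimension at most $d$} if there are a standard
Borel space $V$, a countable-to-one Borel map $\beta:V\to X$, and a Borel
simplicial complex on $V$ of dimension at most $d$ with the following property: its
components are contractible, and their vertex sets are the sets $\beta^{-1}(C)$,
one for each class $C$. This is the definition of Gaboriau (\cite{Gab02}), written
on the quotient of a field of complexes by a smooth action of $\R$.

\begin{proposition}\label{chains}
Let $d\geq3$. The relation $\R$ has geometric dimension at most $d$ if and only if
it has a flat rewriting of $d$-chains.
\end{proposition}

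\begin{proof}
Suppose that the complex is given, and let $\Sigma_C$ be its component over $C$.
The map $\beta$ induces a chain map $\psi$ from $\Sigma_C$ to the full simplex on
$C$. Both augmented chain complexes are exact. Working simplex by simplex and by
induction on the degree, we can therefore choose a chain map $\varphi$ in the
opposite direction, and a homotopy $h$ with
$\mathrm{id}-\psi\varphi=\partial h+h\partial$. Each choice is among countably many
chains. On $d$-chains, put $q=\psi\varphi+h\partial$. Then
\[
\partial q(c)=\psi\varphi(\partial c)+\partial h(\partial c)=\partial c .
\]
If $\partial c=0$, then $\varphi(c)$ is a $d$-cycle of a contractible complex of
dimension at most $d$, so it vanishes and $q(c)=0$. Thus $q$ is a flat rewriting.

The converse is the construction of Eilenberg and Ganea (\cite{EG}). A flat
rewriting $q$ is idempotent, and $\partial$ maps $qP(C)$ isomorphically onto the
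group $Z$ of $(d-1)$-cycles of the simplex on $C$. Take the $(d-1)$-skeleton of
this simplex. For each $(e,n)\in E(C)\times\N$, attach a triangulated
$(d-1)$-sphere at the least vertex of $e$. The resulting complex is
$(d-2)$-connected, and its homology in degree $d-1$ is
$Z\oplus\bigoplus_{\N}P(C)$. Since $P(C)=qP(C)\oplus(1-q)P(C)$, the formula
\[
\theta(c_0,c_1,\dots)=\bigl(\partial c_0,\ (1-q)c_0+qc_1,\ (1-q)c_1+qc_2,\ \dots\bigr)
\]
defines an isomorphism from $\bigoplus_{\N}P(C)$ onto this homology group.

As $d-1\geq2$, the Hurewicz theorem and simplicial approximation represent the
image under $\theta$ of each basis element $(e,n)$ by a simplicial map from a
finite triangulation of $S^{d-1}$. There are countably many such maps. Choose one
and attach its simplicial mapping cone. The new complex has dimension at most $d$.
It is simply connected and acyclic, hence contractible. Finally, let $\beta$ fix
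the points of $C$ and send each vertex added for $(e,n)$ to the least vertex
of~$e$.
\end{proof}

\section{Bernoulli extensions and descent}

In this part, we start with a flat rewriting that depends on independent random
labels, and we remove the labels. The argument is the same for paths and for
chains. We begin with its deterministic step, which takes place in a single class.

\subsection{Infinite compositions}

\begin{lemma}\label{composition}
Let $B_0\subset B_1\subset\cdots$ be sets with union a class $C$, and let
$N_j\geq j$ be integers. Let $q_1,q_2,\dots$ be rewritings of $C$. Suppose that,
for all large $j$,
\begin{equation}\tag{$*_j$}
q_j\text{ is flat on }B_{N_{j+1}}\qquad\text{and}\qquad
q_j(E(B_j))\subset P(B_{N_j}).
\end{equation}
Then the sequence $Q_j=q_1\circ q_2\circ\dots\circ q_j$ is eventually constant at
each element of $P(C)$, and its limit is a flat rewriting.
\end{lemma}

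\begin{proof}
Let $p\in P(C)$. For large $j$ we have $p\in P(B_{j+1})$. By $(*_{j+1})$, the
parallel elements $p$ and $q_{j+1}(p)$ both belong to $P(B_{N_{j+1}})$. By $(*_j)$
they have the same image under $q_j$. Hence
\[
Q_{j+1}(p)=Q_{j-1}\bigl(q_j(q_{j+1}(p))\bigr)=Q_{j-1}\bigl(q_j(p)\bigr)=Q_j(p).
\]
So the limit exists and is a rewriting. If $p$ and $p'$ are parallel, then
$q_j(p)=q_j(p')$ for large $j$, and therefore $Q_j(p)=Q_j(p')$.
\end{proof}

\rem The order of composition is essential. The newest rewriting is applied first,
and its predecessor erases the change that it makes to $p$. No bound on $Q_{j-1}$
is needed. This is why we will never have to estimate the measure of a saturated
set, and why the invariance of the measure plays no role.

\subsection{Removing the labels}

Let $(K,\kappa)$ be a standard probability space. By the Feldman--Moore theorem
(\cite{FM}), fix Borel automorphisms $g_0=\mathrm{id},g_1,g_2,\dots$ of $X$ whose
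graphs have union $\R$. Put $B_j(x)=\{g_0x,\dots,g_jx\}$.

\begin{definition}[Bernoulli extension, see \cite{BHI}]
Let $\widetilde X$ be the space of pairs $(x,\xi)$ with $x\in X$ and
$\xi\in K^{[x]}$, where $[x]$ is the class of $x$. The relation $\widetilde\R$
identifies $(x,\xi)$ and $(y,\xi)$ when $(x,y)\in\R$, and $\widetilde\Ss$ does so
when $(x,y)\in\Ss$. A probability measure $\mu$ on $X$ lifts to
$\widetilde\mu=\int\delta_x\otimes\kappa^{[x]}\,d\mu(x)$.
\end{definition}

The map $(x,\xi)\mapsto(x,(\xi(g_ix))_i)$ identifies $\widetilde X$ with a Borel
subset of $X\times K^{\N}$. A class of $\widetilde\R$ is a class $C$ together with
a labelling $\xi\in K^C$. A rewriting of $\widetilde\R$ is thus a Borel family
$\tau^\xi$ of rewritings of the classes $C$. We call it a \emph{random flat
rewriting} if, for every $C$, the rewriting $\tau^\xi$ is flat for
$\kappa^C$-almost every $\xi$.

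Fix a random flat rewriting $\tau$. We approximate it by rules that read finitely
many labels. For $e\in E(C)$, let $W_m(e)$ be the union of the sets $B_m(y)$ over
the vertices $y$ of $e$. For $\eta\in K^{W_m(e)}$ and $p\in P(C)$, put
\[
\pi_m(e,\eta,p)=\kappa^{C\smallsetminus W_m(e)}
\bigl\{\zeta\ ;\ \tau^{\eta\cup\zeta}(e)=p\bigr\}.
\]
This is a Borel function of $(e,\eta,p)$. At most one $p$ satisfies
$\pi_m(e,\eta,p)>1/2$. Let $\tau_m(e,\eta)$ be this $p$ if it exists, and $e$
otherwise. In both cases $\tau_m(e,\eta)$ is parallel to $e$. We also write
$\tau_m(e,\xi)$ when $\xi$ is defined on a set containing $W_m(e)$.

The sets $W_m(e)$ increase to $C$. By martingale convergence, $\pi_m(e,\xi,p)$
tends almost surely to the indicator of $\{\tau^\xi(e)=p\}$, for each of the
countably many $p$. So, almost surely, $\tau_m(e,\xi)=\tau^\xi(e)$ for all large
$m$. Define Borel functions on $X$ by
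\begin{align*}
a_{j,m}(x)&=\kappa^{[x]}\bigl\{\xi\ ;\ \tau_m(e,\xi)\neq\tau^\xi(e)
\text{ for some }e\in E(B_j(x))\bigr\},\\
b_{j,N}(x)&=\kappa^{[x]}\bigl\{\xi\ ;\ \tau^\xi(e)\notin P(B_N(x))
\text{ for some }e\in E(B_j(x))\bigr\}.
\end{align*}
Since $E(B_j(x))$ is finite, for all $j$ and $x$ we have
\begin{equation}\label{limits}
\lim_{m\to\infty}a_{j,m}(x)=0\qquad\text{and}\qquad
\lim_{N\to\infty}b_{j,N}(x)=0.
\end{equation}

Let $\Omega=K^{\N}$, with the measure $\kappa^{\N}$. Let $\R_\Omega$ be the
relation on $X\times\Omega$ that identifies $(x,\omega)$ and $(y,\omega)$ when
$(x,y)\in\R$. A parameter $\omega$ is shared by all the classes, so that it can be
fixed by Fubini's theorem.

\begin{proposition}\label{seed}
Let $N_j\geq j$ and $m_j\geq0$ be integers. There is an $\R_\Omega$-invariant Borel
set $Y\subset X\times\Omega$ on which $\R_\Omega$ has a flat rewriting, with the
following property: if $x\in X$ satisfies
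\begin{equation}\label{series}
\sum_{j\geq1}\bigl(a_{N_{j+1},m_j}(x)+b_{j,N_j}(x)\bigr)<\infty,
\end{equation}
then $(x,\omega)\in Y$ for almost every $\omega$.
\end{proposition}

\begin{proof}
Put $D_j(x)=\{g_lg_ix\ ;\ i\leq N_{j+1},\ l\leq m_j\}$. This set contains
$W_{m_j}(e)$ for every $e\in E(B_{N_{j+1}}(x))$. Join two distinct points of $X$
when they lie in a common $D_j(x)$. The $g_i$ are bijections, so this Borel graph
has bounded degree. It has a Borel proper colouring $c_j:X\to\N$
(\cite[\S4]{KST}). Thus $c_j$ is injective on every $D_j(x)$.

For $\omega\in\Omega$, let $q_j^\omega$ be the rewriting of $\R$ determined by
\[
q_j^\omega(e)=\tau_{m_j}(e,\omega\circ c_j).
\]
It is Borel jointly in $\omega$ and its argument. Let $Y$ be the set of pairs
$(x,\omega)$ such that $q_1^\omega\circ\dots\circ q_j^\omega$ is eventually
constant at each element of $P([x])$, with a flat limit. All the quantifiers here
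range over countable sets, so $Y$ is Borel. It is invariant, and the limit is a
flat rewriting of $\R_\Omega|_Y$.

Fix $x$ and $j$, and consider condition $(*_j)$ for $q_j^\omega$ and the sets
$B_i=B_i(x)$. Since $j\leq N_{j+1}$, this condition only depends on the finite
family
\[
\bigl(q_j^\omega(e)\bigr)_{e\in E(B_{N_{j+1}}(x))}.
\]
The restriction of $\omega\circ c_j$ to $D_j(x)$ has law $\kappa^{D_j(x)}$. So this
family has the same law as $(\tau_{m_j}(e,\xi))_e$, where $\xi$ has law
$\kappa^{[x]}$. The latter equals $(\tau^\xi(e))_e$ outside an event of probability
$a_{N_{j+1},m_j}(x)$. The rewriting $\tau^\xi$ is almost surely flat, so it
satisfies $(*_j)$ outside an event of probability $b_{j,N_j}(x)$. Consequently,
\[
\kappa^{\N}\bigl\{\omega\ ;\ q_j^\omega\text{ fails }(*_j)\bigr\}
\leq a_{N_{j+1},m_j}(x)+b_{j,N_j}(x).
\]
Suppose that \eqref{series} holds. By the Borel--Cantelli lemma, almost every
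$\omega$ satisfies $(*_j)$ for all large $j$. Lemma~\ref{composition} then gives
$(x,\omega)\in Y$.
\end{proof}

\begin{theorem}\label{descent}
Let $\mu$ be any Borel probability measure on $X$.
\begin{enumerate}
\item If $\widetilde\R$ is treeable over $\widetilde\Ss$ $\widetilde\mu$-almost
everywhere, then $\R$ is treeable over $\Ss$ $\mu$-almost everywhere.
\item Let $d\geq3$. If $\widetilde\R$ has geometric dimension at most $d$
$\widetilde\mu$-almost everywhere, then so does $\R$, $\mu$-almost everywhere.
\end{enumerate}
\end{theorem}

\begin{proof}
Use paths for the first statement and $d$-chains for the second. By
Proposition~\ref{paths} or~\ref{chains}, the relation $\widetilde\R$ has a flat
rewriting on an invariant conull Borel set $Z$. Extend it by the identity outside
$Z$. The set of $x$ such that $(x,\xi)\in Z$ for $\kappa^{[x]}$-almost every $\xi$
is Borel, invariant and conull. After restricting to it, we have a random flat
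rewriting.

By \eqref{limits} and dominated convergence, we can choose first all the
$N_j\geq j$, and then all the $m_j$, so that
\[
\int b_{j,N_j}\,d\mu\leq2^{-j}\qquad\text{and}\qquad
\int a_{N_{j+1},m_j}\,d\mu\leq2^{-j}.
\]
Then \eqref{series} holds for $\mu$-almost every $x$, so the set $Y$ of
Proposition~\ref{seed} is conull for $\mu\otimes\kappa^{\N}$. By Fubini's theorem,
there is an $\omega$ such that $\{x\ ;\ (x,\omega)\in Y\}$ is $\mu$-conull. This
set is Borel and invariant, and $\R$ has a flat rewriting on it. A second
application of Proposition~\ref{paths} or~\ref{chains} ends the proof.
\end{proof}

\rem The converse statements hold by lifting the graph or the complex. If
$\widetilde\R$ has geometric dimension $2$, our argument only bounds the dimension
of $\R$ by $3$.

\section{Strongly treeable groups}

We now apply descent to group actions. For a locally compact group, we assemble a
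Poisson process from the labels of a cross section, which proves the main theorem
(th.~\ref{main}). For a countable group, the estimates of the previous part do not
depend on the point, and this gives a more precise statement
(th.~\ref{countable}).

\subsection{Locally compact groups}

Let an lcsc group $G$ act on $X$ by a free Borel action. A \emph{cross section} is
a Borel set $A\subset X$ that meets every orbit and for which there is a
neighbourhood $U$ of the identity with $Ux\cap A=\{x\}$ for all $x\in A$. Cross
sections always exist (Kechris, \cite{Kec92}). The orbit relation restricts to a
countable Borel equivalence relation $\R_A$ on $A$. The map $G\times A\to X$ is
Borel, surjective and countable-to-one, so it has a Borel right inverse. We can
therefore write
\[
x=\alpha_A(x)\,\rho_A(x),\qquad\text{with }\alpha_A:X\to G\text{ and }
\rho_A:X\to A\text{ Borel}.
\]
The action is \emph{treeable} if $\R_A$ is (see \cite{CGMT}). It is treeable
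\emph{almost everywhere} if this holds on a $G$-invariant conull Borel set. The
next lemma shows in particular that the choice of $A$ is irrelevant.

\begin{lemma}\label{pullback}
Suppose that $\R_A$ is treeable. Let $\R'$ be a countable Borel equivalence
relation on a standard Borel space $Z$, and let $U$ be a neighbourhood of the
identity. Suppose that a Borel map $\Phi:Z\to X$ satisfies
$\Phi(z')\in(G\smallsetminus U)\,\Phi(z)$ whenever $z$ and $z'$ are distinct and
$\R'$-equivalent. Then $\R'$ is treeable.
\end{lemma}

\begin{proof}
Partition $G$ into Borel sets $G_n$, for $n\in\N$, with $G_nG_n^{-1}\subset U$. Put
$f=\rho_A\circ\Phi$, and let $n(z)$ be the index of the piece that contains
$\alpha_A(\Phi(z))$. If $f(z)=f(z')$ and $n(z)=n(z')$, then $\Phi(z')\in U\Phi(z)$.
Since the action is free, $(f,n)$ is injective on each $\R'$-class.

Fix a treeing of $\R_A$, and place over $z$ the tree that contains $f(z)$. The
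relation $\R'$ acts on this field by $(z',z)\cdot(z,v)=(z',v)$. Choose Borel
automorphisms $(h_i)_{i\in\N}$ of $A$ whose graphs have union $\R_A$, and let
$i(z,v)$ be the least $i$ with $h_iv=f(z)$. The map $(z,v)\mapsto(i(z,v),n(z))$ is
injective on each orbit of vertices. The vertices at which it is lexicographically
least form a Borel fundamental domain, and Theorem~\ref{alvarez} applies.
\end{proof}

Suppose that $G$ is not compact. Let $K$ be the space of locally finite subsets of
$G\times[0,1]$. Let $\kappa$ be the law of the Poisson process whose intensity is
the product of a right Haar measure and Lebesgue measure. The \emph{Poisson action}
is
\[
g\cdot\Pi=\{(ug^{-1},t)\ ;\ (u,t)\in\Pi\}.
\]
It preserves $\kappa$, whether or not $G$ is unimodular. Almost every $\Pi$ is
nonempty and has distinct second coordinates, so the action is free on an invariant
conull Borel set. For discrete $G$, it is a Bernoulli shift.

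\begin{theorem}\label{main}
For a noncompact lcsc group $G$, the following are equivalent:
\begin{enumerate}
\item the Poisson action of $G$ is treeable almost everywhere;
\item $G$ is strongly treeable;
\item $G$ is measure strongly treeable.
\end{enumerate}
\end{theorem}

\begin{proof}
The implications $3\Rightarrow2\Rightarrow1$ follow from the definitions. Assume 1,
and let $K_0\subset K$ be an invariant conull Borel set on which the action is free
and treeable. Consider a free Borel action of $G$ on $X$, a Borel probability
measure $\mu$ on $X$, and a cross section $A$. We first show that the Bernoulli
extension $\widetilde\R_A$, with labels in $(K,\kappa)$, is treeable almost
everywhere.

For $y\in A$, put $V_y=\{u\in G\ ;\ \rho_A(uy)=y\}$. Let $x\in A$. If $hx\in A$,
then $V_{hx}h=\{g\ ;\ \rho_A(gx)=hx\}$. So these sets form a countable partition of
$G$ as $h$ varies. For a labelling $\xi$ of the $\R_A$-class of $x$, define
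\[
\Phi(x,\xi)=\bigcup_{h\,:\,hx\in A}
\bigl\{(uh,t)\ ;\ (u,t)\in\xi(hx),\ u\in V_{hx}\bigr\}.
\]
The number of points of $\Phi(x,\xi)$ in a given Borel set is a Borel function of
$(x,\xi)$. When $\xi$ has law $\kappa^{[x]}$, the terms of the union are
independent Poisson processes on the sets $V_{hx}h\times[0,1]$. Their intensities
are the restrictions of the original one, by right invariance. Hence $\Phi(x,\xi)$
has law $\kappa$, for every $x\in A$. If $gx\in A$, the change of index
$h\mapsto hg^{-1}$ gives
\[
\Phi(gx,\xi)=g\cdot\Phi(x,\xi).
\]

It follows that $Z=\Phi^{-1}(K_0)$ is an $\widetilde\R_A$-invariant Borel set, of
full measure over every $x\in A$. Let $U$ be a neighbourhood as in the definition
of the cross section $A$. If $x$ and $gx$ are distinct points of $A$, then
$g\notin U$. Lemma~\ref{pullback}, applied to $\Phi:Z\to K_0$, shows that
$\widetilde\R_A|_Z$ is treeable.

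Now apply Theorem~\ref{descent} to $\R_A$ and the measure $(\rho_A)_*\mu$, with
$\Ss$ the equality relation. We obtain an invariant conull Borel set $A_0\subset A$
on which $\R_A$ is treeable. The Borel set $\rho_A^{-1}(A_0)$ is $G$-invariant and
$\mu$-conull, and $A_0$ is a cross section for it. This proves 3.
\end{proof}

\begin{corollary}\label{subgroups}
Every closed subgroup of a strongly treeable lcsc group is measure strongly
treeable, and hence strongly treeable.
\end{corollary}

\begin{proof}
We use induction of actions, as in \cite{CGMT}. Let $H$ be closed in the strongly
treeable group $G$. Let $H$ act freely on $X$, and let $\mu$ be a probability
measure on $X$. The induced space $G\times_HX$ is a free Borel $G$-space that
contains $X$ equivariantly. As $G$ is measure strongly treeable, its action is
treeable on an invariant Borel set $X'$ with $\mu(X\cap X')=1$. Apply
Lemma~\ref{pullback} to the inclusion into $X'$ of a cross section for the action
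of $H$ on $X\cap X'$.
\end{proof}

\subsection{Countable groups}

Let $\Gamma$ be a countably infinite group and $\Lambda$ a subgroup. Let
$(K,\kappa)$ be any standard probability space such that $\kappa$ is not a point
mass. The Bernoulli shift on $K^\Gamma$, given by
$(g\cdot\eta)(\gamma)=\eta(\gamma g)$, is free almost everywhere. Write $\R^B$ and
$\Ss^B$ for the orbit relations of $\Gamma$ and $\Lambda$ on it.

\begin{theorem}\label{countable}
Let $\R$ and $\Ss$ be the orbit relations of $\Gamma$ and $\Lambda$ for a free
Borel action of $\Gamma$ on $X$.
\begin{enumerate}
\item Suppose that $\R^B$ is treeable over $\Ss^B$ almost everywhere. Then there is
a Borel family of graphs $(\T^\omega)_{\omega\in\Omega}$ on $X$ such that, for
every $x\in X$, the graph $\T^\omega$ collapses to a tree on $\Gamma x$ for almost
every $\omega$. In particular, $\R$ is treeable over $\Ss$ almost everywhere for
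every Borel probability measure.
\item Suppose that $\R^B$ has geometric dimension at most $d$ almost everywhere,
where $d\geq3$. Then so does $\R$, for every Borel probability measure.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition~\ref{paths} or~\ref{chains}, the relation $\R^B$ has a flat
rewriting on an invariant conull Borel set $K_0\subset K^\Gamma$ on which the
action is free. Given $x\in X$ and $\xi\in K^{\Gamma x}$, put
$\eta(\gamma)=\xi(\gamma x)$. If $\eta\in K_0$, then
$\gamma x\mapsto\gamma\cdot\eta$ is a bijection between the two orbits. It respects
$\Lambda$-orbits, and it does not depend on the choice of $x$ in its orbit. Use it
to transport the flat rewriting to a rewriting $\tau^\xi$ of $\Gamma x$. If
$\eta\notin K_0$, let $\tau^\xi$ be the identity. This defines a random flat
rewriting.

Take for $(g_i)$ an enumeration of $\Gamma$. Once $\Gamma x$ is identified with
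$\Gamma$ by $\gamma x\mapsto\gamma$, neither the sets $B_j(\gamma x)$ nor the map
$\xi\mapsto\tau^\xi$ depend on $x$. The order on $X$ only affects the orientation
of the edges or simplices $e$, and both $\tau^\xi$ and $\tau_m$ commute with a
change of orientation. So the functions $a_{j,m}$ and $b_{j,N}$ are constant. By
\eqref{limits}, we can choose $N_j$ and $m_j$ so that \eqref{series} holds for
every $x$.

The set $Y$ of Proposition~\ref{seed} then has full measure over every $x$. In
case 1, Proposition~\ref{paths} gives a Borel graph on $Y$, and we let $\T^\omega$
be its section at $\omega$. In case 2, Proposition~\ref{chains} gives a complex
over $Y$. For a given $\mu$, almost every section $\{x\ ;\ (x,\omega)\in Y\}$ is
$\mu$-conull, which gives the remaining assertions.
\end{proof}

\rem Suppose that $\Gamma$ is strongly treeable and that $\Ss^B$ is a free factor
of $\R^B$. A complement is then treeable, being a subrelation of a treeable
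relation (\cite{Gab00}, \cite{JKL}). So $\Lambda$ gives a free factor in every free
Borel action of $\Gamma$, almost everywhere for every measure.

\medskip

It is proved in \cite{CGMT} that every free pmp action of the fundamental group of
a compact aspherical $n$-manifold, with $n\geq2$, has geometric dimension at most
$n-1$. Applying this to the Bernoulli shift, we can drop the invariance of the
measure.

\begin{corollary}
Let $\Gamma$ be the fundamental group of a compact aspherical manifold of dimension
$n\geq4$. Every free Borel action of $\Gamma$ has geometric dimension at most $n-1$
almost everywhere, for every Borel probability measure. \qed
\end{corollary}

\rem In all these results the discarded null set depends on the measure, and the
hypothesis concerns a specific action. They therefore decide neither
$\mathbf{BST}=\mathbf{MST}$ nor $\mathbf{ST}=\mathbf{T}$.

\end{document}
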